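\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,textwidth=160mm,textheight=232mm,centering]{geometry}
\usepackage{amssymb,mathtools,microtype}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}
\allowdisplaybreaks[1]
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbb I}
\newcommand{\one}{\mathbf 1}
\newcommand{\A}{\mathbf A}
\newcommand{\MM}{\mathbf M}
\newcommand{\PP}{\mathcal P}
\newcommand{\XX}{\mathcal X}
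\newcommand{\ZZ}{\mathcal Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}
\title[A limit law for the concentration of divisors]{A limit law and a mean value formula for the concentration of divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $\Delta(n)$ be the Erd\H{o}s--Hooley function. We prove the asymptotic formula $\sum_{n\le x}\Delta(n)\sim\Psi(\log\log\log x)\,x(\log\log x)^{1+\zeta}$, where $\Psi$ is a positive almost periodic function and $\zeta$ is the equal-sums exponent of Ford, Green and Koukoulopoulos. We also prove a limit law for $\Delta(n)/(\log\log n)^{\zeta}$, again almost periodic in $\log\log\log x$. In particular, their conjecture that $\Delta(n)=(\log\log n)^{\zeta+o(1)}$ for almost all $n$ holds. The proof describes the largest clusters of divisors, up to a factor $1+o(1)$, by weighted binary trees whose boundary conditions record the small primes. Exchanging branches of these trees between different scales gives the almost periodicity.
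\end{abstract}
\maketitle

\section{Introduction}

For a positive integer $n$, let
\[
 \Delta(n)=\max_{u\in\R}\#\{d\mid n:u<\log d\le u+1\}.
\]
The two basic questions about this function, which go back to Erd\H{o}s and to Hooley \cite{Hoo}, ask for its size at a typical integer and for its mean value. The book of Hall and Tenenbaum \cite{HT} treats both.

Maier and Tenenbaum \cite{MT84,MT09} proved that $\Delta(n)>1$ for almost all $n$, and placed its typical size between two powers of $\log\log n$. The best exponents in the literature are $0.3533\ldots$ from below, due to Ford, Green and Koukoulopoulos \cite{FGK}, and $0.6102\ldots$ from above, due to La Bret\`eche and Tenenbaum \cite{BT23}. For the mean value, Koukoulopoulos and Tao \cite{KT} gave the first upper bound by a power of $\log\log x$. The present bounds are
\[
 x(\log\log x)^{1.3533}\ll\sum_{n\le x}\Delta(n)\ll x(\log\log x)^{5/2},
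\]
by Ford, Koukoulopoulos and Tao \cite{FKT} and La Bret\`eche and Tenenbaum \cite{BT25}, respectively.\footnote{A remark in \cite{FKT} quotes a lower bound with exponent $3/2$ from a preprint version of \cite{BT25}. The published version does not claim it, and it is incompatible with Theorem~\ref{thm:mean}.}

The lower bounds come from a random set $\A\subset\N$ that contains each $i$ independently with probability $1/i$. Let $\beta_k$ be the supremum of those $c<1$ such that $\A\cap[D^c,D]$ has $k$ subsets of equal sum with probability $1-o(1)$, and put
\[
 \zeta=\limsup_{k\to\infty}\frac{\log k}{\log(1/\beta_k)}.
\]
It is shown in \cite{FGK} that $\zeta>0.3533$ and that $\Delta(n)\ge(\log\log n)^{\zeta-o(1)}$ for almost all $n$.

\begin{conjecture}[Ford--Green--Koukoulopoulos {\cite[Conjecture~2]{FGK}}]\label{conj}
For almost all $n$, $\Delta(n)=(\log\log n)^{\zeta+o(1)}$.
\end{conjecture}

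For a fixed number of divisors, the model is known to be exact. Let $\alpha_k$ be the supremum of the $a$ such that almost all $n$ have $k$ divisors within a factor $1+(\log n)^{-a}$ of each other. Hou and Zhao \cite{HZ} and Mao and Song \cite{MS} proved that $\alpha_k=\beta_k/(1-\beta_k)$.

We go beyond the exponent, and beyond the order of magnitude, to asymptotic formulas. Almost periodicity is meant in the sense of Bohr. Probability measures on $(0,\infty)$ are compared in the bounded Lipschitz metric, after taking logarithms.

\begin{theorem}\label{thm:law}
There is an almost periodic family $(\mu_u)_{u\in\R}$ of probability measures on $(0,\infty)$ such that, for every bounded continuous $\psi$,
\[
 \frac1x\sum_{3\le n\le x}\psi\Bigl(\frac{\Delta(n)}{(\log\log n)^{\zeta}}\Bigr)
 =\int\psi\,d\mu_{\log\log\log x}+o(1)\qquad(x\to\infty).
\]
\end{theorem}

\begin{theorem}\label{thm:mean}
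There is an almost periodic function $\Psi$, bounded away from zero, such that
\[
 \sum_{n\le x}\Delta(n)=\bigl(\Psi(\log\log\log x)+o(1)\bigr)\,x(\log\log x)^{1+\zeta}.
\]
\end{theorem}

An almost periodic family is tight, so Theorem~\ref{thm:law} contains Conjecture~\ref{conj}. The proof also gives $\zeta\le\log2/\log5<0.431$ and $\alpha_k\asymp\beta_k\asymp k^{-1/\zeta}$. We do not decide whether $\Psi$ and $\mu_u$ are constant.

Both theorems are deduced from a statement about the Poisson process $\PP$ on $(0,\infty)$ with intensity $da/a$. We call $\log a$ the \emph{time} of a point $a$. Let $\PP(s,t]$ be the set of points with times in $(s,t]$, and put $N_t=|\PP(0,t]|$. For a finite family $B$ of real numbers, let $\Sigma B$ be its sum and let $\langle B\rangle$ be the convolution of the measures $\delta_0+\delta_a$, $a\in B$. For a finite measure $m$, put $\Delta^\ell(m)=\sup_xm((x,x+\ell])$ and $\Delta=\Delta^1$. Write $\Delta_t=\Delta(\langle\PP(0,t]\rangle)$.

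Call a function $\phi$ from $[0,\infty)$ to a metric space \emph{asymptotically almost periodic} if, for each $\eps>0$, there are $x_0$, $h>0$ and a partition of $[x_0,\infty)$ into finitely many classes with the following property. Whenever $x,x'$ lie in one class, $z,z'\ge0$ and $|z-z'|\le h$, the values $\phi(x+z)$ and $\phi(x'+z')$ are within $\eps$. A bounded measurable function of this kind with values in a separable Banach space is an almost periodic function plus $o(1)$. This follows on applying to its moving averages the theorem of Fr\'echet \cite[Section~4.7]{ABHN}, which gives this conclusion for bounded uniformly continuous functions whose translates are totally bounded.

\begin{theorem}\label{thm:model}
Fix $r\ge0$, a nonzero finitely supported measure $m$, and a measurable map $a\mapsto\tilde a=a+O(1/a)$. Put $m_t=m*\langle\tilde a:a\in\PP(r,t]\rangle$, and assume that almost surely no two atoms of any $m_t$ differ by exactly $1$.
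\begin{enumerate}[label=\textup{(\alph*)}]
\item Almost surely $\Delta(m_t)\asymp\Delta_t\asymp t^\zeta$ for $t\ge1$, with random implied constants.
\item The function $x\mapsto e^{-\zeta x}\Delta(m_{e^x})$ is asymptotically almost periodic in the metric of convergence in probability.
\item Almost surely $\lim_{h\downarrow0}\limsup_{t\to\infty}\Delta^{1+h}(m_{(1+h)t})/\Delta^{1-h}(m_t)=1$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:trees} attaches a free energy to a weighted binary tree, extending the recursion of \cite{FGK} for binary flags. Section~\ref{sec:upper} shows that it limits every family of close sums. Its starting point is a quantitative form of the translated subset-sum estimates in \cite[Lemma~5]{HZ} and \cite[Theorem~3.6]{MS}, which build on \cite{FGK}. Section~\ref{sec:lower} gives a matching construction, one step of which is the argument of \cite{MT84}. Section~\ref{sec:ap} compares different scales. Section~\ref{sec:integers} passes to the integers, using Arratia's coupling \cite{Arr} and the splitting of prime factors that underlies \cite{KT,FKT}.

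Logarithms are to base $e$, and $\kappa=\log3-1$. The diameter of a vector is that of its set of coordinates. We write $\one=(1,\ldots,1)$, $x_+=\max(x,0)$, and $\I$ for an indicator.

\section{Weighted trees and their free energy}\label{sec:trees}

A \emph{tree} is a finite nonempty set $U$ of vertices of the infinite rooted binary tree, closed under taking the parent $v^-$ of a vertex $v$. Its \emph{leaves} are the $|U|+1$ children that lie outside $U$, and they form the set $\partial U$. Let $U_g$ be the set of descendants of $g$ in $U$, including $g$. The letters $u,w$ denote the children of the vertex under discussion.

\emph{Weights} are positive numbers with $Y_v\ge\frac52Y_{v^-}$. The root has weight $1$, and its parent is given weight $0$. Equal weights are ordered lexicographically. Put $Y(S)=\sum_{v\in S}Y_v$ and $S_y=\{v\in U:Y_v>y\}$.

Process the vertices by increasing weight, maintaining a \emph{defect} $\eta_g$ at each processed vertex. When $v$ is reached, let $v=g_0,g_1,\ldots,g_m$ be the path to the root, and put
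\[
 D_h=Y_{v^-}\log2-\eta_{g_1}-\cdots-\eta_{g_h},\qquad
 \chi_v(D)=Y_v\log(2+e^{D/Y_v}),\qquad q_{v,h}=\chi_v'(D_h).
\]
Give $v$ the defect $\eta_v^0=Y_v\log4-\chi_v(D_0)$, and replace $\eta_{g_h}$ by $\chi_v(D_{h-1})-\chi_v(D_h)$ for $1\le h\le m$. The defects on the path then add up to $Y_v\log4-\chi_v(D_m)\le Y_v\log\frac43$. Since $2^{2/5}<\frac43$, induction gives
\begin{equation}\label{eq:basic}
 D_h\ge Y_{v^-}\log\tfrac32,\qquad
 \tfrac13\le\chi_v'\le\tfrac25\ \text{ on }[0,D_0],\qquad
 \log\tfrac65\le\eta_v^0/Y_v\le\log\tfrac43.
\end{equation}
Thus each step multiplies the defects of the proper ancestors of $v$ by factors in $[\frac13,\frac25]$. The final defect $\eta_g$ depends only on $Y_{g^-}$ and the weighted subtree $U_g$. For $g\in U\cup\partial U$, define
\[
 \Phi_g=\log2\sum_{x\in\partial U\text{ below }g}Y_{x^-}-\sum_{v\in U_g}\eta_v .
\]
The value at the root is the \emph{free energy} $F(U)=F(U,Y)$. Put $G(U)=F(U)-Y(U)$. For the root alone, $G=\kappa$.

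A \emph{column} is a vector $\omega\in\{0,1\}^{\partial U}$. We call $v$ \emph{constant}, and put $c_v=1$, if $\omega$ is constant on the leaves below $v$; otherwise $c_v=0$. The \emph{choice} at $v$ is the difference between the entries at the first leaves below $u$ and below $w$. If $S\subseteq U$ is closed under descendants, let $\omega_S$ be the list of choices in $S$. It determines $\omega$ below each vertex of $S$ up to an additive constant, and exactly if that vertex is not constant.

Define a probability measure $\nu_g$ on the columns below $g$ by revealing the choices in $U_g$ by decreasing weight. If neither child of $v$ is constant, the choice is forced. If exactly one is constant, the two possibilities have probability $\frac12$. If both are constant, take the largest $h$ such that $g_h\in U_g$ and all previously revealed vertices below $g_h$ are constant. Then choose $0$ with probability $q_{v,h}$, and each of $\pm1$ with probability $(1-q_{v,h})/2$. The two constant columns receive equal mass.

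Let $H_v$ be the conditional entropy of the choice at $v$ given the earlier choices, with $g$ the root unless stated otherwise. By \eqref{eq:basic},
\begin{equation}\label{eq:entropy}
 3^{-|U_g|}\le\nu_g(c_g=1)\le(\tfrac25)^{|U_g|},\qquad
 \begin{cases}1.08\le H_v\le\log3&\text{if $u,w$ are leaves},\\
 H_v\le\log2+\frac25\log\frac32<0.86&\text{otherwise}.\end{cases}
\end{equation}

\begin{lemma}\label{lem:identity}
Every column satisfies
\begin{equation}\label{eq:identity}
 -\int_0^\infty\log\nu_g(\omega_{S_y\cap U_g})\,dy+c_gY_{g^-}\log2=\Phi_g .
\end{equation}
For any other weights $Y'$ we have $F(U,Y')\ge\sum_vY'_vH_v$, with equality if $Y'=Y$. In particular $|F(U,Y)-F(U,Y')|\le\log3\sum_v|Y_v-Y'_v|$.
\end{lemma}

\begin{proof}
Let $W$ be an initial segment of $U_g$ in the order of processing, and let $\eta^W$ be the defects when it has been processed. With $\partial\varnothing=\{g\}$, put
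\[
 \Pi_W=\log2\sum_{x\in\partial W}c_xY_{x^-}-\sum_{v\in W}\eta_v^W\prod_{x\in\partial W\text{ below }v}c_x .
\]
Then $\Pi_\varnothing=c_gY_{g^-}\log2$ and $\Pi_{U_g}=\Phi_g$. If $v$ is processed next, then $\Pi_{W+v}-\Pi_W$ equals $0$, $Y_v\log2$ or $\chi_v(D_h)-c_vD_h$, according as none, one or both of its children are constant. In each case this is $-Y_v$ times the logarithm of the probability of the choice at $v$. Summing gives \eqref{eq:identity}.

Now take the expectation of \eqref{eq:identity} for $Y'$ under the measure belonging to $Y$. Gibbs' inequality and the chain rule give $F(U,Y')\ge\int H(\omega_{S'_y})\,dy\ge\sum_vY'_vH_v$.
\end{proof}

\begin{lemma}\label{lem:tree}
\begin{enumerate}[label=\textup{(\alph*)}]
\item For $g\in U$ put $p=\nu_u(c_u=1)\nu_w(c_w=1)$. The final defects of $g$ and its ancestors add up to at most $\frac43p\eta_g^0$.
\item For $g\in U$, a nonzero linear form vanishes with $\nu_g$-probability at most $\frac23$.
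\item The increment $F(U+x)-F(U)$ at a leaf $x$ does not increase when $U$ is enlarged.
\item The increment $G(U+x)-G(U)$ is negative if $Y_x\le2.6Y_{x^-}$, and positive if $Y_x=5Y_{x^-}$.
\item Let $U_0\subsetneq U$ be a tree, and obtain $Y'$ by multiplying the weights outside $U_0$ by $1+\eps$. Then $G(U,Y')-G(U_0,Y)\ge(1+\eps)\bigl(G(U,Y)-G(U_0,Y)\bigr)+\eps/5$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) As $\chi'_v$ is increasing, a vertex $v\in U_u$ multiplies the defects above $u$ by at most its own factor in the product $\nu_u(c_u=1)$. The same holds for $w$. For the $j$-th ancestor of $g$ we gain a further $(\frac25)^j$ from the path and $(\frac25)^j$ from its weight. The sum is therefore at most $p(\eta_g^0+\frac4{21}Y_g\log\frac43)\le\frac43p\eta_g^0$.

(b) The density of $\nu_g$ with respect to the uniform measure is a product over the vertices with two constant children. The factor is $2q$ if the vertex is constant and $2(1-q)$ otherwise. Take a leaf with nonzero coefficient, with parent $v$ and sibling $w$, and pair columns by flipping this leaf. The form is nonzero at one member of each pair, at least. If $c_w=0$, the two members have equal mass.

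If $c_w=1$, let $\omega$ be the member with $c_v=1$ and $\omega'$ the other. We claim that $\nu_g(\omega)\le\nu_g(\omega')$. The vertex $v$ and its ancestors contribute at most $\frac45\cdot\frac43/\frac65=\frac89$ to the ratio. Any other vertex $z$ has the same indicators in both columns, and its index $h$ for $\omega$ is at least its index $h'$ for $\omega'$. So it contributes at most $1$ if it is constant, and at most $\exp(\frac25(D_{h'}-D_h)/Y_z)$ otherwise. In the second case $D_{h'}-D_h$ is a sum of defects of ancestors of $v$ below which $z$ is the heaviest nonconstant vertex of $\omega$. Each ancestor thus occurs at most once. If $g^*$ is the lowest that occurs, all these $z$ have $Y_z\ge\frac52Y_{g^*}$. Their total contribution is at most $\exp(\frac25\cdot\frac25\cdot\frac53\log\frac43)<\frac98$, which proves the claim. Hence the form is nonzero with probability at least $\frac12\nu_g(c_w=0)+\nu_g(c_v=1)\ge\frac13$.

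(c) We show that adding $x$ multiplies the final defect of each ancestor $g$ by at most $\frac12$. Vertices processed before $x$ act as before, and $x$ contributes at most $\frac25$. For a later $z\in U_g$, the numbers $D_h$ increase by at most $E_z$, the sum of the defects of the common ancestors of $x$ and $z$ at that moment of the old run. Since $(\log\chi_z')'\le2/(3Y_z)$, its factor is multiplied by at most $\exp(2E_z/3Y_z)$. The defect of the $j$-th ancestor of $x$ has been updated at least $j-1$ times before $x$, and each later $z$ below it updates it again. Therefore
\[
 \sum_z\frac{E_z}{Y_z}\le\tfrac25\log\tfrac43\cdot\tfrac53\sum_{j\ge1}(\tfrac25)^{j-1}<0.32,
 \qquad \tfrac25\exp(\tfrac23\cdot0.32)<\tfrac12 .
\]
For distinct leaves $x,x'$ it follows that $\eta_g(U+x)+\eta_g(U+x')\le\eta_g(U)+\eta_g(U+x+x')$ at common ancestors. The other terms of $F$ are additive in $x,x'$. Hence $F(U+x)+F(U+x')\ge F(U)+F(U+x+x')$, as required.

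(d) The proof of Lemma~\ref{lem:identity} shows that $\Pi_{W+v}=Y_v\log\sum\exp(\Pi_W/Y_v)$, summed over the choices at $v$. Just after $x$ is processed, the functions $\Pi$ for $U+x$ and for $U$ differ by values $\chi_x(D_h)-D_h$. The later steps preserve upper and lower bounds on this difference. With $\rho=Y_x/Y_{x^-}$, we get from \eqref{eq:basic}
\[
 \log\bigl(1+2\cdot2^{-1/\rho}\bigr)\le\frac{F(U+x)-F(U)}{Y_x}\le\log\bigl(1+2(\tfrac23)^{1/\rho}\bigr).
\]
The right side is less than $1$ for $\rho\le2.6$, and the left side exceeds $1$ for $\rho=5$.

(e) By Lemma~\ref{lem:identity}, $F(U,Y')\ge(1+\eps)F(U,Y)-\eps\sum_{v\in U_0}Y_vH_v$. It suffices to bound the last sum by $F(U_0)-\frac15$. Restrict a random column to the first leaf below each leaf of $U_0$, and apply \eqref{eq:identity} for $U_0$. By Gibbs' inequality, $H_v$ is at most the mean of minus the logarithm of the probability that the measure for $U_0$ gives to the choice at $v$. Take $x\in U\cap\partial U_0$. With probability at least $\frac35$ it is not constant. Its first entry is then known before $x^-$ is revealed, which excludes a choice of probability at least $\frac3{10}$. So at $x^-$ the inequality improves by $\frac35\log\frac{10}7>\frac15$.
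\end{proof}

A weighted tree $U$ is \emph{feasible} if $G(W)\ge\kappa$ for every tree $W\subseteq U$. By (c), this holds if $U$ can be grown from the root, one vertex at a time, without $G$ ever decreasing. Let $\Lambda_k$ be the infimum of $Y(U)$ over feasible trees with $k$ leaves. It is finite by (d), and nondecreasing in $k$. Since the leaves have mean depth at least $\log_2k$, every weighted tree with $k$ leaves satisfies
\begin{equation}\label{eq:crude}
 Y(U)\gg k^{\log5/\log2}.
\end{equation}

\section{Upper bounds for translated sums}\label{sec:upper}

Condition on the numbers $N_j$, $j\in\N$. List the points of positive time as $a_1,a_2,\ldots$, one unit time interval after another, in random order within each interval. They are then independent. Call $n$ \emph{regular} if, for each $i\le n$, the time interval containing $a_i$ lies within $n^{0.51}$ of $i$. This fails with probability $O(\exp(-n^{0.01}))$.

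\begin{lemma}\label{lem:first}
Let $n$ be regular, $k\le n^{0.44}$, $0\le j<n$ and $z\in\R^k$. For $j<i\le n$ fix subspaces $\Q\one\le W_i\le V_i\le\Q^k$, nonincreasing in $i$, and a coset $C_i$ of $W_i$. Put $d_i=\dim V_i/W_i$. Consider the event that there are $\omega(i)\in C_i\cap\{0,1\}^k$, and $z'$ in the real span of $W_{j+1}$, with
\[
 V_i=\operatorname{span}(\one,\omega(i),\ldots,\omega(n)),\quad
 \|z'\|_\infty\le e^{j+2n^{0.51}},\quad
 \diam\Bigl(z+z'+\sum_{i>j}a_i\omega(i)\Bigr)\le n^2 .
\]
Its probability is at most $\exp\bigl(-jd_{j+1}-\sum_{i>j}d_i+O(n^{0.95})\bigr)$.
\end{lemma}

\begin{proof}
Put $V_{n+1}=W_{n+1}=\Q\one$, and let $J$ be the set of $i$ with $V_i\ne V_{i+1}$. Fix $\omega(i)$ for $i\in J$, in one of at most $2^{k^2}$ ways. For $i\notin J$, fix $\bar\omega(i)\in C_i\cap\{0,1\}^k$ and condition on $a_i$. The vector $z'+\sum_{i\notin J}a_i(\omega(i)-\bar\omega(i))$ lies in the real span of $W_{j+1}$. Its coordinate along a unit vector of $W_i\cap W_{i+1}^\perp$ is $O(e^{i+3n^{0.51}})$. Modulo $\R\one$, it therefore lies in one of
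\[
 \exp\Bigl(\sum_{i>j}i\dim(W_i/W_{i+1})+O(kn^{0.51})\Bigr)
\]
unit cubes. For each cube, the differences between the coordinates of $\sum_{i\in J}a_i\omega(i)$ are confined to intervals of length $O(n^2)$. These linear forms have a nonsingular integer minor of order $|J|$. So $(a_i)_{i\in J}$ lies in a set of volume $O(n^2)^k$, which has probability at most $\exp(-\sum_{i\in J}i+O(kn^{0.51}))$. Multiply the bounds and sum by parts.
\end{proof}

A \emph{test} of length $n$ consists of such subspaces with $j=0$, together with measures $\pi_i$ of mass at most $1$ on $V_i/W_i$. At most $e^D$ sequences of cosets satisfy $-\sum_i\log\pi_i(C_i)<D$. Suppose that at most $\exp(n^{0.9})$ tests of each large length $n$ are fixed in advance. By Lemma~\ref{lem:first} there is a random $n_0$, with
\begin{equation}\label{eq:tail}
 \Prob(n_0>n)\ll\exp(-n^{0.005}),
\end{equation}
such that each $n\ge n_0$ is regular and each of its tests satisfies
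\begin{equation}\label{eq:test}
 -\sum_i\log\pi_i(\omega(i)+W_i)\ge\sum_i\dim V_i/W_i-n^{0.96}
\end{equation}
whenever the $\omega(i)$ generate the $V_i$ and $\diam\sum_ia_i\omega(i)\le n^2$. We may take $n_0$ larger than any absolute constant.

Consider a finite family of at least two finite sets of indices. Split it according to the largest index at which its members disagree, and repeat in each part. This gives a tree $U$ whose leaves are the sets. The index used at $v$ is its \emph{pivot} $n_v$. Put $U(i)=\{v:n_v\ge i\}$. The membership vector $\omega(i)$ of the index $i$ is then a column for $U(i)$. The family is \emph{close} if its sums $\sum a_i$ lie in an interval of length $(\min_vn_v)^2$. Each $U_g$, and each tree contained in $U$, is the tree of a close subfamily.

The \emph{canonical weights} are defined by adding the vertices in order of decreasing pivot, with ties broken lexicographically. Let $Y_v/Y_{v^-}$ be the least multiple of $1/n_v$ in $[2.6,5]$ for which $G$ does not decrease. By Lemmas~\ref{lem:identity} and~\ref{lem:tree}, these weights exist, they are feasible, and
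\begin{equation}\label{eq:canonical}
 G(U(i))\le\kappa+\sum_{v\in U(i)}Y_v/n_v .
\end{equation}

The relations between the sums need not be linearly independent, so we cannot simply test them against the measures $\nu_g$. We now construct tests that allow for this. Fix weights with $Y_v/Y_{v^-}\in[\frac52,5]\cap(100n_v)^{-1}\Z$, and integers $1\le K_g\le\frac1{100}\log n_g$. Fix also $y>0$, a set $S\subseteq S_y$ closed under descendants, and an index $i$.

Let $V_g$ be spanned by $\one$ and the restrictions of the $\omega(i')$, $i'\ge i$, to the leaves below $g$. Let $X_g$ be its quotient by the vectors that are constant below each vertex of $S\cap U_g$. Restriction maps $V_g$ onto $X_u$ and onto $X_w$. Let $L_g$ be the quotient of $V_g$ by the sum of the two kernels. It is a quotient of both $X_u$ and $X_w$, and
\begin{equation}\label{eq:dim}
 \dim X_g+\dim L_g=\dim X_u+\dim X_w+\I_{g\in S\cap U(i)} .
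\end{equation}
Call $g\in U(i)$ \emph{linked} if $\dim V_g<\dim V_u+\dim V_w$. We have $L_g=0$ if $g$ is not linked, and $L_g\ne0$ if $g$ is linked and $u,w\in S$. Call $g$ \emph{small} if no $v\in U(i)_g$ is linked or has $|U(i)_v|>K_v$, and \emph{big} otherwise. A linked vertex with two small children is \emph{special}.

We define measures $\pi_g$ on $X_g$ and $\lambda_g$ on $L_g$, of mass at most $1$. If $g$ is small, $V_g$ contains all columns of $U(i)$ below $g$. Let $\pi_g$ be the image of the measure $\nu_g$ for $U(i)$, and let $\lambda_g=1$. If $g$ is big, put $\theta(\alpha,\beta)=\pi_u(\alpha)\pi_w(\beta)$ for pairs with a common image $l\in L_g$. Let $Z_l$ be the total mass over $l$. By Cauchy--Schwarz, $Z=\sum_l\sqrt{Z_l}\le1$. Put
\[
 \lambda_g(l)=\sqrt{Z_l},\qquad \pi_g=\theta(\alpha,\beta)/\sqrt{Z_l}.
\]
If $g\in S$, multiply $\pi_g$ by the probability of the choice at $g$, computed with $q_{g,0}$. There is one exceptional case, when $g$ is special, $u,w\in S$ and $y<\frac52Y_g$. There we first multiply $\theta$ by $e^{-\xi c_uc_w}$, where $\xi=2\eta_g^0/5Y_g$, and at the end divide both measures by $Z$.

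Evaluating at $\omega(i)$, put $\ell_g=\ell_g(i;y,S)=-\log\pi_g-\sum_{v\in U_g}\log\lambda_v$. We write $\ell$ for its value at the root. For big $g$,
\begin{equation}\label{eq:rec}
 \ell_g=\ell_u+\ell_w-\I_{g\in S}\log(\text{probability of the choice})+\I_{\text{exceptional}}(\xi c_uc_w+2\log Z).
\end{equation}

\begin{lemma}\label{lem:master}
Suppose that a close family has all pivots at least $n_0$, and that
\begin{equation}\label{eq:decay}
 |U_g|+1\le n_g^{0.44},\qquad n_v\le250(\tfrac25)^dn_g\quad\text{if $v$ is $d$ generations below $g$.}
\end{equation}
Put $\mathcal L(i)=\sum_g3^{-|U(i)_g|}Y_g$, summed over the vertices that are special at $i$. For $0\le j<\min_vn_v$ and every $i$ up to the pivot of the root,
\begin{align}
 \int_0^\infty\ell(i;y,S_y)\,dy&\le F(U(i))+\sum_{g\in U(i)}(\tfrac25)^{K_g}Y_g-\tfrac1{100}\mathcal L(i),\label{eq:masterA}\\
 \sum_{i>j}\ell(i;y,S)&\ge\sum_{v\in S}(n_v-j)-O\Bigl(\sum_{g:\ y<n_g^{0.02}Y_g}n_g^{0.96}\Bigr).\label{eq:masterB}
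\end{align}
\end{lemma}

\begin{proof}
Put $I_g=\int\ell_g(i;y,S_y)\,dy+c_gY_{g^-}\log2$. For small $g$, \eqref{eq:identity} gives $I_g=\Phi_g$. For big $g$, the definition of $\eta_g^0$ gives
\[
 -Y_g\log(\text{probability of the choice})+c_gY_{g^-}\log2=(c_u+c_w)Y_g\log2-c_uc_w\eta_g^0 .
\]
Hence $I_g\le I_u+I_w$, and $I_g=I_u+I_w+5Y_g\log Z$ if $g$ is special. In the latter case Lemma~\ref{lem:tree}(b) shows that $\sqrt{Z_0}\le\frac23$ before the modification of $\theta$. The modification reduces $Z_0$ by $p(1-e^{-\xi})$, so $Z\le1-\frac34p(1-e^{-\xi})$. Since $\xi<0.12$, we obtain $5Y_g\log Z\le-1.4p\eta_g^0$.

The sum of $\Phi_g$ over the maximal small vertices is $F(U(i))$ plus the defects of the big vertices. Every big vertex lies on the path from the root to a big vertex $g$ with two small children. By Lemma~\ref{lem:tree}(a), the defects on that path add up to at most $\frac43p\eta_g^0$. If $g$ is special, this is outweighed by $1.4p\eta_g^0$, with $\frac1{100}3^{-|U(i)_g|}Y_g$ to spare. Otherwise $|U(i)_g|>K_g$, and so $p\le(\frac25)^{K_g}$. This proves \eqref{eq:masterA}.

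As $i$ varies, each of $(X_g,\pi_g)$ and $(L_g,\lambda_g)$ is a test of length $n_g$; for $i\le j$ we replace it by the zero quotient. It is determined by $j$ and by data on $U_g$ alone. These are the shape, the pivots, the ratios $Y_v/Y_{v^-}$, the $K_v$, the set $S\cap U_g$, the set of $v$ with $y<\frac52Y_v$, and at most $n_g^{0.44}$ columns with their indices. There are fewer than $\exp(n_g^{0.9})$ possibilities, so \eqref{eq:test} applies. By \eqref{eq:decay}, $\sum_{v\in U_g}n_v^{0.96}\ll n_g^{0.96}$. Thus \eqref{eq:dim} gives
\[
 \sum_{i>j}\ell_g\ge\sum_{v\in S\cap U_g}(n_v-j)-O(n_g^{0.96}).
\]
If $y\ge n_g^{0.02}Y_g\ge5^{K_g}Y_g$, then $g\notin S$ and $\ell_g=\ell_u+\ell_w$ for every $i$. For big $g$ this is \eqref{eq:rec}, and for small $g$ all three terms vanish. Descend from the root through such vertices, and apply the last display at the first vertices not of this kind. This gives \eqref{eq:masterB}.
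\end{proof}

\begin{proposition}\label{prop:upper}
Let a close family have least pivot $s\ge n_0$ and greatest pivot $n$. With the canonical weights and $K_g=\lfloor\frac1{100}\log n_g\rfloor$, we have \eqref{eq:decay} and
\[
 sY(U)\le100n,\qquad E:=\sum_vY_vn_v^{0.991}\ll ns^{-0.009},\qquad \sum_i\mathcal L(i)\ll n .
\]
\end{proposition}

\begin{proof}
Use induction on $|U|$, the case $|U|=1$ being trivial. The first inequality for the smaller trees $U(n_v)_g$, with $g$ not the root, gives \eqref{eq:decay} with the constant $100$; here we use \eqref{eq:crude} to bound $|U_g|$. Applied to the children of the root, it gives \eqref{eq:decay} at the root too. Induction also gives $\sigma Y(U(\sigma))\le100n$ for $\sigma>s$. By partial summation, $E\ll s^{-0.009}(sY(U)+n)$.

For any weights $Y'\le Y$ allowed in Lemma~\ref{lem:master}, that lemma with $j=0$ gives
\begin{equation}\label{eq:total}
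 \sum_vY'_vn_v+\tfrac1{100}\sum_i\mathcal L(i)\le\sum_{i\le n}F(U(i),Y')+O(E).
\end{equation}
Let $C$ be the set of vertices whose children are both leaves, and obtain $Y'$ by multiplying their weights by $0.97$. By Lemma~\ref{lem:identity} and \eqref{eq:entropy}, $F(U(i),Y')\le F(U(i),Y)-1.08\cdot0.03\,Y(C\cap U(i))$. Using \eqref{eq:canonical}, we find $0.0024\,sY(C)\le\kappa n+O(E)$. Every vertex has a descendant in $C$, so $Y(U)\le\frac53Y(C)$. Hence $sY(U)\le69n+O(E)$, which gives the first two assertions. The third is \eqref{eq:total} with $Y'=Y$.
\end{proof}

\section{Constructing close sums}\label{sec:lower}

Let $m_t$ be as in Theorem~\ref{thm:model}, scaled so that every atom has mass at least $1$. Fix $0<\eps\le1$ and an integer $M$. For a large integer $s$, the points up to time $s$ will enter only through the function
\[
 f(o)=m_s\bigl((o,o+1-s^{-1/2}]\bigr),\qquad o\in\OO=s^{-1}\Z\cap[-s^2e^s,s^2e^s].
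\]

Let $T$ be a tree with at most $M$ leaves, or a single leaf, with an order in which children precede their parents. Let $k\in[1,e^{2s}]$ be a power of $1+1/s$. Consider the vectors $o\in\OO^{\partial T}$ with $\sum_xf(o_x)\ge k$. The \emph{record} of such a vector lists, for each $v\in T$ in order, the difference between its entries at the first leaves below $u$ and $w$.

We partition the records into classes $\Omega_b$, $b\in\Z_{\ge0}^T$, so that within $\Omega_b$ each initial segment ending just before $v$ has between $e^{b_v}$ and $e^{b_v+1}$ continuations at $v$. To do so, sort by the size of the fibre in the last coordinate, then in each part by the size of the fibre in the previous coordinate, and so on. A \emph{branching set} is $\{0\}$ or one of these sets of continuations. There are $e^{O_M(s)}$ of them, and they are determined by $\PP(0,s]$.

\begin{definition}
A \emph{cap} of size $k$ consists of $T$, its order, $k$ and a vector $b$ with $\Omega_b\ne\varnothing$. A \emph{design} of level $s$ is a weighted tree $U$ with caps placed on some disjoint subtrees $U_c$, $c\in U\cup\partial U$, each ordered by decreasing weight. Put $b_v=0$ outside the caps, and $p_v=(s-b_v)_++\eps s$. The \emph{cost} of the design is $\sum_vp_vY_v$, and its \emph{size} is the total size of its caps.
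\end{definition}

\begin{proposition}\label{prop:lower}
Almost surely the following holds for all large $s$. Take a design of level $s$ and cost $P$ whose tree is feasible, and put $t=(1+\eps)(s+P/\kappa)$. There are distinct sets $B_x\subseteq\PP(s,t]$ and numbers $o_x\in\OO$, $x\in\partial U$, such that the sums $o_x+\Sigma B_x$ lie in an interval of length $O_\eps(1/s)$. Moreover $o_x=0$ outside the caps, and $\sum_xf(o_x)\ge k$ on each cap of size $k$. In particular, the size of the design is at most $\Delta^{1-h}(m_t)$ for $h=\frac12s^{-1/2}$.
\end{proposition}

We shall solve one equation at each vertex. There may be far more equations than points at a given time, so we need to solve all equations of a suitable form at once.

\begin{lemma}\label{lem:fourier}
For each $\gamma>0$ there is $c>0$ with the following property. Let $\log a_1,\ldots,\log a_n$, where $n\ge\gamma w$, be independent, each uniform on a subinterval of $[-w/2,0]$ of length at least $1$. With probability $1-O_\gamma(e^{-w})$, for every $\theta$ with $e^w\le|\theta|\le e^{w+3}$, at most $n/4$ of the numbers $|\cos\pi\theta a_i|$ exceed $1-c$.
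\end{lemma}

\begin{proof}
For fixed $\theta$ and large $w$, the number $\theta a_i$ is within $2\delta$ of an integer with probability at most $5\delta$. This happens for $n/4$ indices with probability at most $2^n(5\delta)^{n/4}\le e^{-2w}$, if $\delta$ is small in terms of $\gamma$. Sum over a $\delta$-net of values of $\theta$.
\end{proof}

Fix a large absolute integer $R\ge1000$. Divide each time interval $(j^R,(j+1)^R]$ into equal \emph{blocks} of length $\asymp j^{R/10}$. Almost surely, every late block $I$ contains $|I|+O(|I|^{2/3})$ points. A \emph{menu} $\XX_I$ is a set of vectors indexed by these points, obtained as follows. Partition the points into classes. On each class, independently of the others, allow all vectors with entries in $\{0\}$, or in $\{0,1\}$, or in $\{0,-1\}$, or else all vectors with entries in $\{0,\pm1\}$ and a prescribed number of zeros.

\begin{lemma}\label{lem:solve}
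Fix $\gamma>0$. Almost surely the following holds for all large $t=j^R$ and all levels $s\le(1-\gamma)t$. Let $t_1$ be the last block endpoint before $t-2t^{0.9}$. Take any branching set $\ZZ$ of level $s$ and any menus for the blocks $I\subseteq(s,t_1]$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\log|\ZZ|+\sum_I\log|\XX_I|\ge t_1$, and $\sum_{I\subseteq(\sigma,t_1]}\log|\XX_I|\ge t_1-\sigma$ for each block endpoint $\sigma\in[s,t_1]$;
\item for $I\subseteq((1-\gamma)t,t_1]$, the menu is invariant under changes of sign of individual entries, and at least half the entries of each vector are nonzero.
\end{enumerate}
Then every $z$ with $|z|\le e^{t_1}$ is within $1/t$ of a number $o+\sum_{a\in\PP(s,t]}\xi_aa$, where $o\in\ZZ$, $\xi_a\in\{0,\pm1\}$, and $\xi$ belongs to the menu on each of these blocks.
\end{lemma}

\begin{proof}
Let $t_2$ be the first block endpoint after $t_1+t^{0.65}$, and put $d=t_2-t_1$ and $\lambda=\exp(t_1-2t^{0.7})$. We first establish two properties that do not involve the menus.

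Apply Lemma~\ref{lem:fourier}, for each integer $w\in[t^{0.7}-1,3t]$, to the points of the blocks in $(t_1-\gamma w/10,t_1]$, divided by $e^{t_1}$. Almost surely its conclusion holds in all these cases for large $t$. This is the first property.

Next colour the points of $\PP(t_2,t]$ red with probability $0.95$, and blue otherwise. Let $\Gamma$ be the set of combinations of red points with coefficients $0,\pm1$. Divide $\R$ into cells of length $\lambda/10$. The second property is that, for each multiple $x$ of $\lambda/10$ with $|x|\le5te^{t_2}$, at least $\sqrt t$ blue points lie in cells that are contained in $(e^{t_2},e^t]$ and are within $\lambda/10$ of $x+\Gamma$.

To prove it, put $K=t^{0.01}$ and take an integer $l\in[\frac12t^{0.9},t^{0.9}]$. Let $\varphi_l$ be the density of a uniformly random combination of the red points up to time $t_2+l$, plus a uniform element of $[-\lambda/10,\lambda/10]$. Let $n_i$ count the red points with times in $(t_2+i,t_2+l]$. Classifying pairs of combinations by the last unit interval in which they differ gives
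\[
 \E\bigl(\|\varphi_l\|_2^2\mid n_0,\ldots,n_l\bigr)\ll\lambda^{-1}3^{-n_0}+\sum_{1\le i\le l}e^{-t_2-i}3^{-n_i}.
\]
Since $0.95\log3>1.04$, Chernoff's bound gives $3^{-n_i}\le Ke^{-1.01(l-i)}$ for all $i$, with probability $1-O(t^{-c})$ for an absolute $c>0$. By Markov's inequality, with such a probability the support of $\varphi_l$ has measure at least $K^{-2}e^{t_2+l}$ and lies within $Ke^{t_2+l}$ of $0$. The support is symmetric. So its translate by any of our $x$ has $da/a$-measure $\gg K^{-3}$ in $e^{t_2+l}[1/(5K^2),2K]$. With probability $1-O(t^{-c})$ this holds for half the values of $l$. For each $x$, the number of blue points in question is then Poisson with mean at least $t^{0.8}$. There are only $\exp(O(t^{0.7}))$ values of $x$. If $R>1/c$, the Borel--Cantelli lemma gives the second property for all large $t$.

Now condition on $\PP(0,s]$ and on the numbers of points in the later blocks, and label the points of each block at random. There are $\exp(O(t\log t))$ choices of $\ZZ$, of the menus, and of $z\in t^{-2}\Z$. It suffices to show, for each choice, that the two properties hold and the conclusion fails with probability $O(\exp(-t^{1.05}))$.

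On the blocks in $(t_1,t_2]$ let $\XX_I$ consist of all vectors with entries $0,\pm1$. Let $\mu_I$ be the law of $\sum\xi_aa$ for $\xi$ uniform in $\XX_I$. For a fixed function $\varphi$, write $\|\varphi*\mu_I\|_2^2=\|\varphi\|_2^2/|\XX_I|+Q_I$. Then $Q_I$ is at most an average of the absolute autocorrelation of $\varphi$ at the points $\sum(\xi_a-\xi'_a)a$, $\xi\ne\xi'$. Each has density at most $e^{-\inf I}$, so
\begin{equation}\label{eq:off}
 \E|Q_I|\le e^{-\inf I}\|\varphi\|_1^2,\qquad
 \E Q_I^2\le e^{-\inf I}\|\hat\varphi\|_\infty^2\|\varphi\|_2^2 .
\end{equation}

Start with the uniform density on $\ZZ+[0,t^{-2}]$, and convolve successively with the $\mu_I$ up to time $t_1$, obtaining $\varphi$. Call $I$ bad if $Q_I>\exp(t^{0.6}-\inf I)$. By \eqref{eq:off}, more than $\sqrt t$ blocks are bad with probability at most $2^t\exp(-t^{1.1})$. A bad block does not increase the norm, and it has $\log|\XX_I|\ll t^{0.1}$. Outside this event, (i) therefore gives $\|\varphi\|_2^2\le\exp(-t_1+O(t^{0.6}))$.

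Let $\beta$ be the uniform density on $[0,\lambda]$ and put $\psi=\varphi-\varphi*\beta$. Then $\|\hat\psi\|_\infty\le\exp(-ct^{0.7})$ for some $c=c(\gamma)>0$. For $|\theta|\le\exp(t^{0.7}-t_1)$ this comes from $1-\hat\beta$, and for $|\theta|\ge e^t$ from the interval $[0,t^{-2}]$. In between it follows from the random signs in (ii) and the first property.

Convolve $\varphi$ and $\psi$ with the $\mu_I$ in $(t_1,t_2]$, obtaining $\varphi'$ and $\psi'$. By the second bound in \eqref{eq:off}, each step for $\psi$ has $|Q_I|\le\exp(-t_1-ct^{0.7}/4)$ except with conditional probability at most $\exp(-t^{0.6})$. Counting bad blocks as before, we get $\|\psi'\|_2^2\le\exp(-t_2-0.09d)$. Both functions are supported in $[-3te^{t_2},3te^{t_2}]$. By Cauchy--Schwarz, the zero set $Z$ of $\varphi'$ satisfies
\[
 \int\varphi'(x)\frac{|Z\cap[x,x+\lambda]|}{\lambda}\,dx=\int_Z|\psi'|\le e^{-0.04d}.
\]
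So some interval $J\subset[-4te^{t_2},4te^{t_2}]$ of length $\lambda$ has $|J\cap Z|\le e^{-0.04d}\lambda$.

Apply the second property with $x$ nearest to $z$ minus the midpoint of $J$. Condition on the red points and on the cells of the blue points. For each of $\sqrt t$ blue points $a$ there is $g\in\Gamma$ with $z+g-a\in J$ throughout the cell of $a$. These points are independent, with densities at most $20/\lambda$. Hence all the numbers $z+g-a$ lie in $Z$ with probability at most $(20e^{-0.04d})^{\sqrt t}\le\exp(-t^{1.1})$. If one of them lies outside $Z$, then $z$ has the required representation, with error at most $t^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
We first assign a time to each vertex. For $x$ in the simplex of probability vectors on $U$, let $\bar x_v$ be the largest sum of $x$ along a path descending from $v$. Put $t_v=s+(P/\kappa)\bar x_v/\bar x_{\rm root}$, and give the leaves the time $s$. Let $t'_v=\max(t_u,t_w)$, and in this proof write $U(\sigma)=\{v\in U:t_v\ge\sigma\}$.

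Call $g$ \emph{short} at time $\sigma$ if $|U(\sigma)_g|\le\frac1{100}\log\sigma$. For a short $v\in U(\sigma)$, let $g$ be its highest short ancestor. Call $U(\sigma)_g$ its \emph{component}, and let $H_v(\sigma)$ be its conditional entropy under $\nu_g$. For any other $v\in U(\sigma)$, let $H_v(\sigma)$ be $\log2$ times the largest of the numbers $\nu_g(c_g=1)$ over its short children $g$, or $0$ if it has none. If both children are short, the smaller number is at most $\sigma^{-0.004}$, by \eqref{eq:entropy}. Take expectations in \eqref{eq:identity} at the maximal short vertices. Since defects are nonnegative,
\[
 \sum_{v\in U(\sigma)}Y_v\bigl(H_v(\sigma)+\sigma^{-0.004}-1\bigr)\ge G(U(\sigma))\ge\kappa .
\]
Denote the bracket by $r_v(\sigma)$. The numbers $A_v=\int_s^{t_v}r_v\,d\sigma-p_v$ depend continuously on $x$, and $\sum_vY_vA_v\ge0$. By \eqref{eq:entropy},
\begin{equation}\label{eq:sign}
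 r_v\le-0.13\ \text{ on }(s,t_v'],\qquad 0.08\le r_v\le0.11\ \text{ on }(t'_v,t_v].
\end{equation}
In particular $A_v<0$ if $x_v=0$. So the closed sets $\{A_v\ge0\}$ satisfy the hypothesis of the Knaster--Kuratowski--Mazurkiewicz lemma, and they have a common point. Fix this point. By \eqref{eq:sign} and $p_v\ge\eps s$, it has $t_v\ge(1+\eps)t'_v$.

We create a margin by a convex change of time. Put $\delta=1/(2R)$, and define $\phi$ by $\phi(s)=s$ and $\phi'(\sigma)=1+s^{-\delta}-\sigma^{-\delta}$. Let $T_v=\phi(t_v)\le t$ and $T_v'=\phi(t'_v)\le T_v/(1+\eps)$. By \eqref{eq:sign},
\begin{equation}\label{eq:margin}
 \int_s^{t_v}r_v\phi'\,d\sigma\ge p_v+\int_{t'_v}^{t_v}r_v\cdot\bigl(\phi'-\phi'(t_v')\bigr)\,d\sigma\ge p_v+c_\eps T_v^{1-\delta}.
\end{equation}

Start with empty sets $B_x$ and treat the vertices by decreasing weight. At $v$, a point $a$ at which a child is constant will belong to none of the sets below that child. We may add it to all of them. Doing so for at most one child changes the difference between the sums at the first leaves below $u$ and $w$ by $\xi_aa$. Here $\xi_a$ ranges over $\{0\}$, $\{0,1\}$, $\{0,-1\}$ or $\{0,\pm1\}$, according as neither child, only $u$, only $w$ or both are constant at $a$.

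The menu on a block $I$ is defined with reference to $\sigma=\phi^{-1}(\sup I)$. Only the points with two constant children are restricted further. If $v$ is not short, prescribe no zeros on them. If $v$ is short, sort them by the indicators $c_z$ of the vertices of its component already treated. On a class of $n$ points prescribe $\lfloor qn\rfloor$ zeros, where $q$ is the probability that $\nu_g$ gives to the choice $0$ for these indicators.

Let $\ZZ$ be the set of continuations of the current record if $v$ is in a cap, and $\{0\}$ otherwise. Apply Lemma~\ref{lem:solve} with $\gamma=\eps/4$ and the largest $j^R\le T_v$. It lets us make the numbers $o_x+\Sigma B_x$ at the two first leaves agree to within $2/T_v$. The target is small enough, because the sets below $u$ and $w$ only use times up to $T'_v$. When the record of a cap is complete, fix a vector $o$ that has it. By (ii), the sets below $u$ differ from those below $w$. The errors add up to $O_\eps(1/s)$ along each path.

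It remains to check the hypotheses of the lemma. On blocks after $T'_v$ both children are constant and $q\in[\frac13,\frac25]$. This gives (ii) and $\log|\XX_I|\ge1.05|I|$ there. The function $H_v$ involves only the component of $v$ or those of its children. These have $O(\log T_v)$ possible roots, so $O(\log^2T_v)$ vertices ever belong to them, and $H_v$ has $O(\log^2T_v)$ jumps. Each such vertex $z$ obeys its menus up to time $T_z-O(T_z^{1-1/R})$, and is constant after $T_z$.

Discard the blocks meeting these transitional intervals. On any other block, each pattern of indicators in the relevant component occurs with its $\nu_g$-frequency, up to a rounding error of $O(\log\sigma)$ points. There are at most $\sigma^{0.01}$ patterns. Stirling's formula gives $\log|\XX_I|\ge H_v(\sigma)|I|-O(|I|^{2/3})$. Hence, for every $\sigma\in[s,t_v']$,
\[
 \sum_{I\subseteq(\phi(\sigma),t_1]}\log|\XX_I|-\bigl(t_1-\phi(\sigma)\bigr)\ge\int_\sigma^{t_v}r_v\phi'-O(T_v^{1-1/R}\log^2T_v)\ge p_v,
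\]
by \eqref{eq:sign} and \eqref{eq:margin}. Since $\log|\ZZ|\ge b_v\ge s-p_v$, this proves (i). The last assertion follows because $\sum_{a>e^s}|\tilde a-a|\le1/s$ for large $s$.
\end{proof}

\begin{corollary}\label{cor:order}
We have $\Lambda_k\asymp k^{1/\zeta}$, $\alpha_k\asymp\beta_k\asymp k^{-1/\zeta}$ and $\zeta\le\log2/\log5$. Moreover Theorem~\ref{thm:model}(a) holds, and
\begin{equation}\label{eq:reduce}
 \Delta(\langle a_1,\ldots,a_n\rangle)\ll(1+n)^\zeta\,\Delta(\langle a_1,\ldots,a_{\min(n,n_0)}\rangle).
\end{equation}
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:lower} with $\eps=1$ and no caps. For all large $s$ and all $k\ge2$, the set $\PP(s,50s\Lambda_k]$ has $k$ subsets with sums within $O(1/s)$ of each other.

Unions of such families from two consecutive ranges give $\Lambda_{kl}\ll\Lambda_k\Lambda_l$, by Proposition~\ref{prop:upper}. Conversely, take such a family of $kl$ sets and let $s'$ be its $(k-1)$-th largest pivot. The $k-1$ vertices with the largest pivots give $s'\Lambda_k\ll s\Lambda_{kl}$. One of their $k$ leaves has at least $l$ sets below it, which gives $s\Lambda_l\ll s'$. Thus $\Lambda_{kl}\asymp\Lambda_k\Lambda_l$. The limit of $j^{-1}\log\Lambda_{k^j}$ is then within $O(1)$ of $\log\Lambda_k$, and it is additive and monotone in $k$. Hence $\Lambda_k\asymp k^\vartheta$ for some $\vartheta$, and $\vartheta\ge\log5/\log2$ by \eqref{eq:crude}.

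The set $\{\lceil a\rceil:a\in\PP\}$ has the law of $\A$, and almost surely only finitely many points $a>1$ share a ceiling. So Proposition~\ref{prop:upper} gives $\beta_k\Lambda_k\le100$. For $c=1/(51\Lambda_k)$, the set $\A\cap(D^c,D]$ has $k$ subsets with sums within $2\log D$ of each other, with probability $1-o(1)$. By \cite[Lemma~5]{HZ}, this probability tends to zero if $c>\beta_k$. Thus $\beta_k\asymp1/\Lambda_k$ and $\vartheta=1/\zeta$. The estimate for $\alpha_k$ follows from $\alpha_k=\beta_k/(1-\beta_k)$.

The first paragraph now gives $\Delta_t\gg t^\zeta$. Among subsets with sums in a unit interval, the number of distinct parts beyond the index $n_0$ is $O((1+n)^\zeta)$, by Proposition~\ref{prop:upper}. This proves \eqref{eq:reduce} and $\Delta_t\ll t^\zeta$. Finally $\Delta(m_t)\asymp\Delta_t$, since $\sum_{a>1}|\tilde a-a|$ converges almost surely.
\end{proof}

We record one more consequence. If $\mathcal C$ is a set of pairwise incomparable vertices or leaves of a feasible tree, their ancestors form a feasible tree. Hence
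\begin{equation}\label{eq:count}
 |\mathcal C|\ll\Bigl(\sum_{c\in\mathcal C}Y_{c^-}\Bigr)^\zeta\qquad(\text{if }\mathcal C\text{ does not contain the root}).
\end{equation}

\section{Almost periodicity}\label{sec:ap}

In this section we fix a sample outside a null set. Implied constants may depend on it, but not on $\eps$. We first show that designs account for almost the whole of an extremal cluster.

\begin{proposition}\label{prop:extract}
For each $\eps$ there is $M$ such that, for every $s_0$, there are $s_1$ and $h>0$ with the following property. For all large $t$ there is a design, of some level $s\in[s_0,s_1]$, with cost at most $(\kappa+O(\eps))t$ and size at least $\Delta^{1+h}(m_t)-O(\eps t^\zeta)$. Its weighted tree is contained in the tree of a close family of subsets of $\PP(0,t]$, with the canonical weights. For large $\lambda$, the caps below any leaf of $U(\lambda)$ have total size $O(\lambda^\zeta)$.
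\end{proposition}

\begin{proof}
Choose an integer $K$ with $(\frac25)^K\le\eps$, and then $A$ with $5^KA^{-1/2}\le\eps$. Let $M$ be a sufficiently large absolute multiple of $A^{0.44}$, and take $C$ large in terms of these. We may assume that $s_0$ is large.

Choose $s_0\le\sigma_1<\cdots<\sigma_{L+1}$, where $L=\lceil1/\eps\rceil$, and put $d_l=3\sigma_l^{-1/2}$. Let them grow so fast that no two atoms of $m_{C\sigma_l}$ have a difference within $3d_{l+1}$ of $1$. Put $s_1=C\sigma_L$ and $h=d_{L+1}/3$.

Take an interval of length $1+h$ with the greatest $m_t$-mass. For some $l\le L$, at most a proportion $\eps$ of this mass has distance in $(d_{l+1},d_l]$ from the nearer endpoint. Discard that part. The subsets of $\PP(r,t]$ that contribute to the rest have sums within $O(1)$ of each other. So the part of their tree with pivots at least $s_0/2$ belongs to a close family, and we give it the canonical weights.

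The integers $s$ with $N_{s+1}>N_s$ have positive density and distinct values of $N_s$. By Proposition~\ref{prop:upper}, one of them in $[\sigma_l,C\sigma_l]$ satisfies
\begin{equation}\label{eq:fewlinks}
 \mathcal L(j+1)\ll\frac t{s\log C},\qquad j=N_s .
\end{equation}
Let $U$ be the part of the tree with pivots greater than $j$. Its leaves $x$ correspond to distinct sets $B_x\subseteq\PP(s,t]$. The mass retained at $x$ is part of a translate of $m_s$. It cannot come within $d_{l+1}$ of both endpoints, so it lies in an interval of length $1+h-d_l\le1-2s^{-1/2}$. It is therefore at most $f(o_x)$ for some $o_x\in\OO$, and the numbers $o_x+\Sigma B_x$ are within $O(1)$ of each other.

Consider the subtrees $U_c$ with $c\in\partial U(As)$. By Proposition~\ref{prop:upper} and \eqref{eq:crude}, each has at most $M$ leaves, and
\begin{equation}\label{eq:weights}
 sY(U)\ll t,\qquad Y(U(As))\ll t/(As).
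\end{equation}
Each carries mass $O((As)^\zeta)$, by Theorem~\ref{thm:model}(a). Call $c$ bad if $U_c$ has a vertex that is linked at the index $j+1$. A lowest such vertex is special. By \eqref{eq:fewlinks} and \eqref{eq:count}, the bad $c$ carry total mass $O((3^MAt/\log C)^\zeta)=O(\eps t^\zeta)$.

Delete the bad subtrees. On each other $U_c$, round the retained mass down to a power $k$ of $1+1/s$, and place the cap whose class $\Omega_b$ contains the record of $(o_x)$. This design has all the stated properties, except possibly the bound on its cost.

To bound the cost, apply Lemma~\ref{lem:master} to $U$, lowering $K_c$ to $K$ at the roots $c\in U$ of the caps. For each $y$, remove from $S_y$ the vertices of the caps with $5^KY_c\le y$, obtaining $S'_y$. Then
\begin{equation}\label{eq:split}
 \ell(i;y,S_y)=\ell(i;y,S'_y)+\sum_{c:\ 5^KY_c\le y}\ell_c(i;y,S_y).
\end{equation}
Indeed, if such a $c$ is small at $i$, then $U(i)_c$ does not meet $S_y$. If it is big, its ancestors are big and not special, and \eqref{eq:rec} applies.

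Fix a cap in this sum, and put $S=S_y\cap U_c$. As $c$ is not bad, $V_c$ is the whole space at the index $j+1$, and $\dim X_c=|S|$ there. The part of the record on $S$ takes at most $\exp\sum_{v\in S}(b_v+1)$ values in $\Omega_b$. It determines $o$ modulo the kernel of the map to $X_c$. Condition on $\PP(0,s]$ and apply Lemma~\ref{lem:first} with this $j$, taking for $z$ one vector of $\OO^{\partial U_c}$ for each value and putting $z'=o-z$. There are $s^{O_M(1)}$ caps. So the argument for \eqref{eq:test} shows that, for all large $s$, the test $(X_c,\pi_c)$ gains an extra $\sum_{v\in S}(j-b_v)$. Adding the tests $(L_v,\lambda_v)$ as before, we obtain
\[
 \sum_{i>j}\ell_c(i;y,S_y)\ge\sum_{v\in S}(n_v-j)+\sum_{v\in S}(s-b_v)_+-O\bigl((As)^{0.96}\bigr).
\]
Here we used $j=s+O(s^{0.6})$ and $b_v\le s+O(\log s)$. The error term is absent when $S$ is empty.

Apply \eqref{eq:masterB} to $S'_y$, sum \eqref{eq:split} over $i>j$, and integrate in $y$. Compare the result with \eqref{eq:masterA} and \eqref{eq:canonical}. By \eqref{eq:weights} and Proposition~\ref{prop:upper}, all error terms are $O(\eps t)$, including $\sum_c(\frac25)^KY_cn_c$. We conclude that
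\[
 \sum_c\sum_{v\in U_c}(Y_v-5^KY_c)_+(s-b_v)_+\le(\kappa+O(\eps))t .
\]
The cost exceeds the left side by at most $5^KMs\sum_cY_c+sY(U(As))+\eps sY(U)=O(\eps t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:model}]
Part (a) has been proved. Fix a small rational $\eps$. Take $M,s_1,h$ from Proposition~\ref{prop:extract}, with $s_0$ large enough for Proposition~\ref{prop:lower} and $h\le\frac12s_1^{-1/2}$. Let $\delta$ be a small absolute multiple of $\eps$, and choose $K$ with $(\frac25)^K\le\delta$.

We use the following observation. Suppose that a tree has at least $K$ vertices in its subtree at $g$, and that further vertices are added below $g$. Then $G$ changes by the same amount as it does for this subtree regarded as a tree in its own right, with root weight $Y_g$, up to an error of at most $2\delta Y_g$. Indeed, only the defects of $g$ and its ancestors distinguish the two changes, and each has been multiplied by $\frac25$ or less at least $K-1$ times.

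A \emph{type} $\tau$ is a tree $U_0$ with $K$ vertices, together with a cell in a fixed finite partition of its weights with ratios at most $5$. The cells have $\ell^1$-diameter at most $\delta$. A \emph{graft} of type $\tau$ is a design whose tree contains $U_0$, whose weights on $U_0$ lie in the cell, whose caps avoid $U_0$, and in which
\begin{equation}\label{eq:graft}
 G(W)\ge G(U_0)-2\delta\qquad\text{for every tree }W\supseteq U_0\text{ that it contains}.
\end{equation}
Let the integer $B$ bound the last implied constant in Proposition~\ref{prop:extract}. For a level $s\in[s_0,s_1]$, a type $\tau$ and $z\in\eps\Z\cap[0,B]$, put
\[
 P_{s,\tau,z}(\lambda)=\min\Bigl(\frac2\eps,\ \frac1\lambda\inf\{\text{cost of a graft of level $s$, type $\tau$ and size at least }z\lambda^\zeta\}\Bigr).
\]
Call $\lambda$ and $\lambda'$ equivalent if all the integers $\lfloor P_{s,\tau,z}/\eps\rfloor$ agree at $\lambda$ and $\lambda'$. There are finitely many classes. We claim that, for all large equivalent $\lambda,\lambda'$ and all large $\rho$,
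\begin{equation}\label{eq:transplant}
 \frac{\Delta^{1-h}(m_{(1-\eps)\lambda'\rho})}{(\lambda'\rho)^\zeta}\ge\frac{\Delta^{1+h}(m_{\lambda\rho})}{(\lambda\rho)^\zeta}-O(\eps^\zeta).
\end{equation}

Take the design of Proposition~\ref{prop:extract} for $t=\lambda\rho$, and consider its subtrees $U_g$ with $g\in\partial U(\lambda)$. By Proposition~\ref{prop:upper} and \eqref{eq:count}, $Y(U(\lambda))\ll\rho$ and there are $O(\rho^\zeta)$ of them. Delete those with fewer than $K$ vertices. Delete also those of cost greater than $\lambda Y_g/\eps$; by \eqref{eq:count} there are $O((\eps\rho)^\zeta)$ of these.

In each remaining $U_g$, let $U_{0,g}$ consist of the first $K$ vertices in the order of decreasing pivots. Remove the caps that meet $U_{0,g}$, keeping their vertices. For large $\lambda$, these operations lose $O(\eps^\zeta t^\zeta)$ in size and add at most $\eps\lambda Y_g$ to the cost of each $U_g$.

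After division of its weights by $Y_g$, each $U_g$ is a graft. To see this, start from $U_{0,g}$ and the path from the root to $g$, and add the other vertices of $W$ in the order of decreasing pivots. By the definition of the canonical weights and Lemma~\ref{lem:tree}(c), $G$ does not decrease. The observation above then gives \eqref{eq:graft}.

Let $P_g$ be the cost of this graft, and round its size down to $z_g\lambda^\zeta$ with $z_g\in\eps\Z$. By equivalence, there is a graft of the same level and type, with size at least $z_g\lambda'^\zeta$ and cost at most $\lambda'(P_g/\lambda+2\eps)$. Put it in place of $U_g$, keeping the old weights on $U_{0,g}$ and multiplying its other weights by $(1+\eps)Y_g$. All ratios remain at least $\frac52$.

The new tree is feasible. Let $U^\circ$ be the union of $U(\lambda)$ and the $U_{0,g}$, which is part of the old feasible tree. By \eqref{eq:graft}, Lemmas~\ref{lem:identity} and~\ref{lem:tree}(e), and the observation, adding any nonempty part of a new graft below $U_{0,g}$ increases $G$ by at least $(\eps/5-O(\delta))Y_g\ge0$. Thus $G(W\cup U^\circ)\ge G(U^\circ)$ for every $W$. Lemma~\ref{lem:tree}(c) gives
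\[
 G(W)\ge G(W\cap U^\circ)+G(W\cup U^\circ)-G(U^\circ)\ge\kappa .
\]

The new design has cost at most $(\kappa+O(\eps))\lambda'\rho$, of which $O(\eps\lambda'\rho)$ comes from $U(\lambda)$. Delete grafts in decreasing order of cost divided by $z_g$, until the cost is at most $(1-3\eps)\kappa\lambda'\rho$. This reduces $\sum_gz_g$ by a proportion $O(\eps)$, plus at most $B$. Proposition~\ref{prop:lower} now gives \eqref{eq:transplant}.

The case $\lambda'=\lambda$ proves (c). By symmetry and monotonicity in $t$, \eqref{eq:transplant} also shows that the function in (b) is asymptotically almost periodic for our sample. The partition used depends only on finitely many rational parameters and on the finite lists of caps of levels $s_0,\ldots,s_1$. So it belongs to a fixed countable family. Outside an event of arbitrarily small probability, finitely many partitions and thresholds therefore suffice for a given accuracy. Their common refinement proves (b).
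\end{proof}

\section{From prime factors to divisors}\label{sec:integers}

The mean value comes from rare integers with twice the usual density of prime factors up to some point. Two lemmas describe the divisors formed from those primes. For a finite measure $m$, put $Q_w(m)=e^w\Delta^{\exp(-w)}(m)$. The first lemma is an exponential form of Tenenbaum's moment method \cite{Ten85}.

\begin{lemma}\label{lem:poly}
Let $a_1,\ldots,a_n$ be independent, with densities at most $\rho_1,\ldots,\rho_n$, and put $\mu=2^{-n}\langle a_1,\ldots,a_n\rangle$. Suppose that $H\ge2^{-n}Q_w(m)$ and $H\ge2^{i-n}\rho_i|m|$ for every $i$, where $|m|$ is the mass of $m$. Then $Q_w(m*\mu)$ has $L^p$-norm $O_p(n^2H\log(2+e^w|m|/H))$ for each $p<\infty$.
\end{lemma}

\begin{proof}
By scaling assume $w=0$. Let $\varphi_i(x)$ be the mass of $m*\langle a_1,\ldots,a_i\rangle$ on $(x,x+2]$. Put $H_0=3n^22^nH$ and $J_i=\int(e^{\varphi_i/H_i}-1)$, so that $H_0J_0\le4|m|$.

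If we take $H_i=H_{i-1}$, then $J_i$ is $2J_{i-1}$ plus a nonnegative cross term of conditional mean at most $\rho_iJ_{i-1}^2$. We do so if the cross term is at most $2J_{i-1}/n$. Otherwise we take $H_i=2H_{i-1}$, and then $J_i\le J_{i-1}$ by convexity. In either case $H_iJ_i\le4|m|2^i(1+1/n)^i$. Markov's inequality now shows that each step doubles $H_i$ with conditional probability at most $1/n$. Thus $\E H_n^p\ll_pH_0^p$. Finally $\varphi_n\ge2^nQ_0(m*\mu)$ on an interval of length $1$, so $2^nQ_0(m*\mu)\le H_n\log(1+J_n)$.
\end{proof}

Take a Poisson process of intensity $2\,da/a$ on $(0,1]$. Let $\varrho_w$ be the law of the sum of a uniformly random subset of its points exceeding $e^{-w}$. The limit $\varrho_\infty$ is a random Bernoulli convolution of the kind studied in \cite{PSS}. Fix a Schwartz function $k$ whose Fourier transform is $1$ on $[-1,1]$ and vanishes off $[-2,2]$. Put $k_w(x)=e^wk(e^wx)$ and $g_w=\varrho_{\lfloor0.9w\rfloor}*(k_{w+1}-k_w)$.

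\begin{lemma}\label{lem:flat}
For some $c>0$ we have $\Prob(\|g_w\|_\infty>e^{-cw})\ll e^{-cw}$.
\end{lemma}

\begin{proof}
Each assertion below holds outside an event of exponentially small probability. Split the points into independent processes of rates $1.8$, $0.1$ and $0.1$, giving convolution factors $\mu',\mu'',\mu'''$. Fix a small $\delta>0$. Condition on the counts in unit time intervals, and apply Lemma~\ref{lem:poly} with $m=\delta_0$ and the points in order of time. Since $0.9\cdot1.8\log2>1$, this gives $Q_w(\mu')\le e^{\delta w}$. Lemma~\ref{lem:fourier} gives $|\hat\mu''|\le e^{-c_1w}$ on the spectrum of $k_{w+1}-k_w$, where $0<c_1<\frac12$.

Hence $g=\mu'*\mu''*(k_{w+1}-k_w)$ satisfies $\|g\|_\infty\ll e^{\delta w}$ and $\|g\|_2^2\ll e^{(\delta-2c_1)w}$. Let $\mu$ be the factor of $\mu'''$ coming from the points above $e^{-c_1w}$. There are between $c_1w/20$ and $c_1w$ of them, with densities at most $e^{c_1w}$. Lemma~\ref{lem:poly} with $m=g^2\,dx$ gives $Q_w(g^2*\mu)\le e^{-c_1w/100}$, if $\delta$ is small. Since $g*\mu=g*\mu*k_{w+2}$, Cauchy--Schwarz yields $\|g_w\|_\infty^2\le\|g*\mu\|_\infty^2\ll Q_w(g^2*\mu)$.
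\end{proof}

Almost surely, therefore, $\sum_w\|g_w\|_\infty$ converges. It follows that $\varrho_\infty$ has a continuous, compactly supported density $\varrho$, and that $\varrho_{0.99j}*k_{\lfloor1.1j\rfloor}\to\varrho$ uniformly. Bounding an interval from above and below by band-limited functions, we get, uniformly for $x\in\R$ and $\frac13\le\ell\le3$,
\begin{equation}\label{eq:local}
 e^j\varrho_{0.99j}\bigl((x,x+\ell e^{-j}]\bigr)=\ell\varrho(x)+o(1)\qquad(j\to\infty).
\end{equation}

Let $\mathcal R_j$ be the event that $(e^{-w},1]$ contains more than $w/\log2$ points for each $w=1,\ldots,j$. These events decrease to an event $\mathcal R_\infty$ of positive probability. On $\mathcal R_j$, Lemma~\ref{lem:poly} applies to $\varrho_w$ with $H=e$, so $\I_{\mathcal R_j}Q_w(\varrho_w)$ has $L^p$-norm $O_p(w^3)$ for $w\le j$. Also
\[
 Q_j(\varrho_j)\ll\|\varrho_j*k_j\|_\infty\ll1+\sum_{w<j}\min\bigl(\|g_w\|_\infty,Q_w(\varrho_w)\bigr).
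\]
By Lemma~\ref{lem:flat} and H\"older's inequality,
\begin{equation}\label{eq:Lp}
 \E\,\I_{\mathcal R_j}Q_j(\varrho_j)^p\ll_p1 .
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:law} and~\ref{thm:mean}]
We prove both statements in a model with independent prime exponents, and then return to the integers up to $x$. For an integer, $\Delta^\ell$ refers to the counting measure on the logarithms of its divisors, and $\tau$ is the number of its divisors.

The prime number theorem gives $\sum_{p\le y}1/p=\log\log y+c_0+O((\log y)^{-2})$. Put $t_y=\sum_{p\le y}1/p-c_0$. Following \cite{Arr}, assign to a point $a$ with time in $(t_{p-1},t_p]$ the prime $p(a)=p$. Then $\log p(a)=a+O(1/a)$. With independent Poisson variables $Z_{p,i}$ of mean $1/(ip^i)$, put
\[
 \MM_y=\prod_{a\in\PP(-c_0,t_y]}p(a)\cdot\prod_{p\le y}\prod_{i\ge2}p^{iZ_{p,i}} .
\]
The exponents are independent and geometric. So $\Prob(\MM_y=n)=n^{-1}\prod_{p\le y}(1-1/p)$ when $n$ has no prime factor above $y$.

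Almost surely only finitely many primes are repeated. Given $\MM_w$, apply Theorem~\ref{thm:model} to its divisor measure, with $r=t_w$ and $\tilde a=\log p(a)$. The hypothesis holds because $e$ is irrational. Letting $w\to\infty$, we see that all three conclusions hold for $\MM_y$, at time $t_y$. This gives the limit law of Theorem~\ref{thm:law} for $\Delta(\MM_y)$.

We next compute $\E\Delta^\ell(\MM_y)$ for $\frac12\le\ell\le2$. Put $t=t_y$ and $S_j=N_j\log2-j$, and let $J$ be the first integer in $[0,t]$ at which $S_j$ is greatest. The weight $e^{S_j}$ changes our law to the law $\Prob_j$ with doubled intensity on the times $(0,j]$. Hence
\begin{equation}\label{eq:tilt}
 \E\Delta^\ell(\MM_y)=\sum_{0\le j\le t}\E_j\bigl(\I_{J=j}e^{-S_j}\Delta^\ell(\MM_y)\bigr).
\end{equation}
Divide all points by $e^j$. Under $\Prob_j$, those with times in $(0,j]$ give the process defining $\varrho_j$; let $\Sigma_j$ be their sum. The later points give an independent copy $\PP'$ of $\PP(0,\infty)$, whose quantities we mark with a prime. The event $J=j$ is $\mathcal R_j\cap\mathcal D_{t-j}$, where $\mathcal D_n$ means that $S'_i\le0$ for all $i\le n$. The event $\mathcal D_\infty$ has positive probability.

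We have
\[
 e^{-S_j}\Delta^\ell(\MM_y)\le X\,Q_j(\varrho_j)\,(2+\Sigma_j)\,\Delta'_{\lfloor t\rfloor-j}.
\]
Here $X$ accounts for the $Z_{p,i}$, the points with times outside $(0,\lfloor t\rfloor]$, and the displacement $\sum|\log p(a)-a|$. Both $X$ and $\Sigma_j$ have bounded moments of every order. On $\mathcal D_n$ we have $N'_n\le2n$, and Lemma~\ref{lem:poly} shows that $\Delta(\langle a'_1,\ldots,a'_i\rangle)$ has $L^p$-norm $O_p(i^3)$ for $i\le N'_n$. So \eqref{eq:reduce} and \eqref{eq:tail} show that $\I_{\mathcal D_n}\Delta'_n$ has $L^p$-norm $O_p((1+n)^\zeta)$. By \eqref{eq:Lp}, the $j$-th variable in \eqref{eq:tilt} has $L^p$-norm $O_p((1+t-j)^\zeta)$.

Let $j$ and $t-j$ tend to infinity. With $\Prob_j$-probability $1-o(1)$, the primes of times beyond $j/100$ are distinct and have total displacement $o(1)$. The earlier primes contribute $2^{N_{j/100}}\Gamma_j$ divisors, say, with logarithms $o(e^j)$. The variable $\Gamma_j$ converges in law to a positive integrable variable $\Gamma$, and it is independent of the later points. By \eqref{eq:local}, we have, in probability,
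\begin{equation}\label{eq:profile}
 e^{-S_j}\Delta^\ell(\MM_y)=\ell\,\Gamma_j\,\Delta'_\varrho(t-j)+o\bigl((t-j)^\zeta\bigr),\qquad
 \Delta'_\varrho(n)=\sup_z\sum_{B\subseteq\PP'(0,n]}\varrho(z-\Sigma B).
\end{equation}

A fixed continuous $\varrho\ge0$ of compact support is a uniform limit, with bounded supports, of functions $x\mapsto m((Ax,Ax+1])$, where $m$ is finitely supported and no two of its atoms differ by $1$. The error in $\Delta'_\varrho(n)$ is then an arbitrarily small multiple of $\Delta'_n$. Apply Theorem~\ref{thm:model} to the points $Aa$, with $r=\log A$. It shows that $e^{-\zeta u}\Delta'_\varrho(e^u)$ is asymptotically almost periodic in probability, and almost surely bounded away from zero. The same holds for the random $\varrho$, since it can be approximated by finitely many fixed functions outside an event of small probability.

By uniform integrability, there is an almost periodic $\Psi_0\gg1$ with
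\[
 \E\Gamma\cdot\E\bigl(\I_{\mathcal R_\infty\cap\mathcal D_\infty}\Delta'_\varrho(n)\bigr)=\bigl(\Psi_0(\log n)+o(1)\bigr)n^\zeta .
\]
Summing over $j$ in \eqref{eq:tilt} gives
\begin{equation}\label{eq:modelmean}
 \E\Delta^\ell(\MM_y)=\bigl(\ell\,\Psi(\log t)+o(1)\bigr)t^{1+\zeta},\qquad
 \Psi(u)=\int_0^1v^\zeta\Psi_0(u+\log v)\,dv .
\end{equation}

Now put $y=x^{1/(\log\log x)^2}$, so that $t=t_y\sim\log\log x$. Let $\mathbf n$ be a uniformly random integer in $[1,x]$, and write $n_y$ for the part of an integer $n$ composed of primes up to $y$. The fundamental lemma of the sieve gives $\Prob(\mathbf n_y=d)\sim\Prob(\MM_y=d)$, uniformly for $d\le\sqrt x$. By Rankin's trick, $\sum\tau(d)/d=o(1)$ over the possible values $d>\sqrt x$. Hence both theorems hold for $\Delta(\mathbf n_y)$.

As $\Delta(n)\ge\Delta(n_y)$, it remains to show, for each $\delta>0$, that the excess $\theta(n)=(\Delta(n)-(1+\delta)\Delta(n_y))_+$ satisfies
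\begin{equation}\label{eq:large}
 \Prob(\theta(\mathbf n)>0)=o(1),\qquad\E\theta(\mathbf n)=o(t^{1+\zeta}).
\end{equation}
For small $h$, put $\Theta=(\Delta^{1+h}(\MM_{x^3})-(1+\delta)\Delta^{1-h}(\MM_y))_+$. By Theorem~\ref{thm:model}(c), $\Theta$ vanishes for all large $x$ outside an event $\mathcal E_h$, and $\Prob(\mathcal E_h)\to0$ as $h\to0$. By \eqref{eq:modelmean} and monotonicity, replacing $x^3$ by $y$ changes $\E\Theta$ by $o(t^{1+\zeta})$. So \eqref{eq:profile} gives $\E\Theta=o(t^{1+\zeta})$. We transfer these facts to $\mathbf n$ by dilating the logarithms of the primes, which removes the constraint on their sum.

Call $n$ good if $n_w\le D$ and its prime factors above $w$, listed with multiplicity, have logarithms more than $2$ apart and satisfy $\sum1/\log p\le h^2$. The identity $\log n=\sum_{p^i\mid n}\log p$ and the inequality $\Delta(dn)\le\tau(d)\Delta(n)$ give the standard bound $\sum_{n\le z}\Delta(n)\ll z\,\E\Delta(\MM_x)$ for $z\le x$. With the same inequality, it shows that the integers that are not good contribute an arbitrarily small amount to \eqref{eq:large}, on the scales $1$ and $t^{1+\zeta}$, if $w$ and then $D$ are large.

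Put $h'=h^2/\log D$ and take $\lambda\in[1,1+h']$. When $\MM_x$ is good, keep $\MM_w$ and multiply the points of $\PP(t_w,t_x]$ by $\lambda$. The new points again give distinct primes, and the logarithm of each divisor is multiplied by $\lambda$ up to an additive error $O(h^2)$. So $\theta(\MM_x)$ is at most the value of $\Theta$ for the new points. These have the law of $\PP(t_w,t_{x^3}]$ conditioned on an event of probability $\gg1$.

Let $\Sigma$ be the sum of $\PP(t_w,t_{x^3}]$. We have $\Prob(\mathbf n=n)\ll(\log x)\,e^{-|\log x-\log n|}\,\Prob(\MM_x=n)$. For $\psi(z)=z$ or $\psi(z)=\I_{z>0}$, it follows that
\[
 \E\bigl(\I_{\rm good}\,\psi(\theta(\mathbf n))\bigr)\ll(\log x)\,\E\bigl(\I_{\MM_w\le D}\,\psi(\Theta)\,e^{-|\log x-\log\MM_w-\Sigma/\lambda|}\bigr).
\]
Averaging over $\lambda$ bounds the right side by an absolute multiple of
\[
 \frac1{h'}\E\bigl(\psi(\Theta)\,\I_{|\Sigma/\log x-1|\le2h'}\bigr)+o\bigl(\E\psi(\Theta)\bigr).
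\]
For $\psi(z)=z$ this is $o(t^{1+\zeta})$. The variable $\Sigma/\log x$ converges in law to a multiple of a Dickman variable, which has bounded density. It is asymptotically independent of any fixed event, since the points of bounded time contribute $o(1)$ to it. So for $\psi(z)=\I_{z>0}$ the upper limit is $O(\Prob(\mathcal E_h))$. Letting $h\to0$ proves \eqref{eq:large}, and with it both theorems.
\end{proof}

\section{Concluding Remark}

Two questions are left open. The first is the value of $\zeta$. Corollary~\ref{cor:order} expresses it through the explicit recursion of Section~\ref{sec:trees}, as $1/\zeta=\log\Lambda_k/\log k+O(1/\log k)$, but we have no closed form.

The second is whether the almost periodic dependence really occurs. As in renewal theory, an oscillation would be expected only if the logarithms of the weights in the extremal trees were asymptotically confined to a lattice. We expect that they are not, so that $\Psi$ is constant and $\Delta(n)/(\log\log n)^\zeta$ has a single limiting distribution, but we have not proved this.

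\section*{Declaration on the use of AI}
This paper, including its proofs, was produced by an AI system. It has not been refereed.

\end{document}
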